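\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Hessian estimates with Osgood phases]{Hessian estimates for the Lagrangian mean curvature equation with Osgood critical and supercritical phases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Lagrangian mean curvature equation in $\R^n$, $n\ge2$, with critical and supercritical phase. If the phase has a regular modulus of continuity $\omega$, we prove that an interior Hessian estimate holds exactly when $\int_0dt/\omega(t)=\infty$. Log-Lipschitz phases are therefore allowed. The estimate is explicit. For Lipschitz supercritical phases we obtain the optimal exponential dependence on the gradient, and for the special Lagrangian equation at the critical phase we obtain it up to a logarithm in the exponent. We also prove a linear gradient estimate which needs no continuity of the phase.
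\end{abstract}

\maketitle

\section{Introduction}

For a function $u$ on a domain in $\R^n$, $n\ge2$, the graph of $Du$ is a Lagrangian submanifold of $\R^n\times\R^n$. If $\lambda_1\ge\cdots\ge\lambda_n$ are the eigenvalues of $D^2u$, its \emph{phase} $\theta$ is given by
\begin{equation}\label{LE}
F(D^2u):=\sum_{i=1}^n\arctan\lambda_i=\theta(x),
\end{equation}
and its mean curvature vector is $J\nabla\theta$, where $J$ is the complex structure \cite{HL}. With $\theta$ prescribed, \eqref{LE} is the \emph{Lagrangian mean curvature equation}. With $\theta$ constant, it is the \emph{special Lagrangian equation}. Following Yuan \cite{Y2}, the value
$$\Theta_n:=(n-2)\pi/2$$
is called \emph{critical}, and larger values \emph{supercritical}. We treat $\theta\ge\Theta_n$. The range $\theta\le-\Theta_n$ follows by changing the sign of $u$.

We first recall the case of constant phase, writing $M$ for a bound on the gradient. Interior Hessian estimates go back to Heinz \cite{He} for $n=2$. Warren-Yuan proved the bound $\exp(CM)$ for $n=2$ \cite{WmY1} and treated the critical phase for $n=3$ \cite{WmY2}. For $n\ge3$, Wang-Yuan \cite{WdY} proved the bound $\exp(CM^{2n-2})$, and $\exp(CM^{2n-4})$ at the critical phase; see Shankar \cite{Sh} for a pointwise approach. No estimate holds for $|\theta|<\Theta_n$ \cite{NV,WdY0}. For supercritical constants, Ding \cite{D1} obtained $\exp(CM)$. Mooney-Shankar \cite{MS} gave examples showing that $\exp(CM)$ cannot be improved, and asked about the dependence at the critical phase.

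For $C^{1,1}$ phases, Hessian estimates are due to Bhattacharya \cite{Ba} and Lu \cite{Lu}. Bhattacharya-Mooney-Shankar \cite{BMS} proved gradient estimates for $C^2$ phases. Zhou \cite{Z} treated Lipschitz phases $\theta\ge\Theta_n+\delta$. The main theorem of Ding \cite{D2} covers all Lipschitz phases $\theta\ge\Theta_n$, with a constant obtained by compactness. Chen-Zhou-Zhu \cite{CZZ} recently added the gradient estimate for such phases when $n\ge3$, and deduced regularity of viscosity solutions. Since there are counterexamples with H\"older phases \cite{Ba,Z}, the Lipschitz condition has been regarded as sharp. We show that it can be weakened, and we find the threshold.

\begin{definition}
A \emph{modulus} is a continuous, concave, nondecreasing function $\omega$ on $[0,\infty)$ with $\omega(0)=0$. We say that $\theta$ has modulus $\omega$ if $|\theta(x)-\theta(z)|\le\omega(|x-z|)$ for all $x,z$. Put
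$$\omega_*(r)=\int_0^r\frac{\omega(t)}t\,dt.$$
We call $\omega$ \emph{regular} if $0<\omega_*\le C\omega$ on $(0,1]$ for some $C$. We call it \emph{Osgood} if $\int_0^1dt/\omega(t)=\infty$.
\end{definition}

A nonzero modulus is regular whenever $t^{-\gamma}\omega(t)$ is nondecreasing near $0$ for some $\gamma>0$.

\begin{theorem}\label{main}
Let $n\ge2$ and $M\ge1$, and let $\omega$ be a modulus with $\omega_*(1)<\infty$. Let $u\in C^2(B_1)$ solve \eqref{LE}, where $\theta\ge\Theta_n$ has modulus $\omega$ and $\osc_{B_1}Du\le M$. Then
\begin{equation}\label{mainest}
\int_0^1\frac{dt}{|D^2u(0)|^{-1}+Mt+\omega_*(t)}\le640\,nM.
\end{equation}
If $\omega$ is regular, then the following are equivalent:
\begin{itemize}
\item[(a)] $\omega$ is Osgood;
\item[(b)] for every $M$, all such solutions satisfy $\sup_{B_{1/2}}|D^2u|\le C(n,\omega,M)$.
\end{itemize}
\end{theorem}

Thus the estimate holds if $\omega(t)$ behaves near $0$ like $t\log\frac1t$ or $t\log\frac1t\log\log\frac1t$, and it fails for $t(\log\frac1t)^{1+\ep}$. This does not conflict with the family in \cite[Appendix II]{D2}, whose gradients are not uniformly bounded (see the Appendix). For Lipschitz phases we have the following explicit bounds.

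\begin{theorem}\label{lip}
Let $u$ be a smooth solution of \eqref{LE} on $B_1$ with $\theta\ge\Theta_n$, $\Lip\theta\le\Lambda$ and $\osc_{B_1}Du\le M$, where $M\ge1$. Then
\begin{itemize}
\item[(i)] $|D^2u(0)|\le\exp\big(640\,nM(M+\Lambda)\big)$;
\item[(ii)] $|D^2u(0)|\le\exp\big(C(n,\delta)M(1+\Lambda)\big)$ if $\theta\ge\Theta_n+\delta$ with $\delta>0$;
\item[(iii)] $|D^2u(0)|\le\exp\big(C(n)M\log(1+M)\big)$ if $\theta$ is constant.
\end{itemize}
\end{theorem}

The exponent in (ii) has the optimal order in both $M$ and $\Lambda$, and so does the exponent in (i) when $\Lambda\ge M$. Part (iii) improves the exponents of \cite{WdY} for every $n\ge3$, and answers the question of \cite{MS} up to the factor $\log(1+M)$. One would expect the bound $\exp(C(n)M(1+\Lambda))$ on the whole range $\theta\ge\Theta_n$. We do not prove this when $\theta$ reaches $\Theta_n$ and $\Lambda\ll M$.

The gradient can be bounded without any continuity of the phase.

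\begin{theorem}\label{grad}
Let $u\in C^2(B_1)$ solve \eqref{LE} with $\theta\ge\Theta_n$ and $\osc_{B_1}\theta<\pi$. Then
$$|Du(0)|\le8\osc_{B_1}u+\frac{n+1}{\pi-\osc_{B_1}\theta}.$$
\end{theorem}

This strengthens the gradient estimates of \cite{BMS,CZZ}. Together with Theorem \ref{main}, it solves the Dirichlet problem with continuous data (Theorem \ref{Diri}) and gives the next result.

\begin{corollary}\label{visc}
Let $u$ be a bounded continuous viscosity solution of \eqref{LE} on $B_1$. Suppose that $\Theta_n\le\theta<n\pi/2$ and that $\theta$ has a regular Osgood modulus $\omega$. Then $u\in C^{1,1}_{\rm loc}(B_1)$, and
$$\|D^2u\|_{L^\infty(B_{1/2})}\le C(n,\omega,\osc_{B_1}u).$$
\end{corollary}

Our proofs do not use the results of \cite{D2,CZZ}. They rest on maximum principles in several points, a method which goes back to Korevaar \cite{K} and Ishii-Lions \cite{IL}. The closest work is that of Hung-Liu-Trudinger \cite{HLT}. They use a three-point maximum principle for the quadratic Hessian and Monge-Amp\`ere equations with Dini right-hand sides, after an earlier two-point argument for $C^1$ right-hand sides. The Osgood condition plays a comparable role in Julin's Harnack inequality \cite{J}. The argument has three steps.
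\begin{itemize}
\item[i)] In \S3 we prove Theorem \ref{grad}. If the gradient were large, there would be one point where the phase is almost critical and another where it is almost $n\pi/2$.
\item[ii)] In \S4 we compare the change of slope of $u$ along a chord of length $r$ with a concave function $p(r)$. At a contact point, the convexity of $\{F\ge\theta\}$ removes all directions transverse to the chord. What remains is an inequality between $\arctan(p/r)-\arctan p'$ and $\omega(r)$, which leads to \eqref{mainest}.
\item[iii)] In \S5 we localize more efficiently. For supercritical phases we use the Legendre transform. For constant phases we construct a subsolution on the minimal graph and show that its support has very small weighted volume.
\end{itemize}

\textbf{Notational convention.} $B_r\subset\R^n$ is the ball of radius $r$ about $0$, and $\osc Du=\sup|Du(x)-Du(z)|$. For symmetric matrices, $|A|$ is the operator norm, $A\cdot B=\tr(AB)$, $A(\xi,\zeta)=A\xi\cdot\zeta$ and $A[\xi]=A(\xi,\xi)$. Given a unit vector $e$, we write $P=I-e\otimes e$ and $A^e=PAP$.

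\section{Preliminary}

The function $F$ is orthogonally invariant and increasing. It satisfies
\begin{equation}\label{elem}
F(A-\ep I)\ge F(A)-n\ep\quad(\ep\ge0),\qquad F(A^e+s\,e\otimes e)=F(A^e)+\arctan s,
\end{equation}
and its derivative at $A$ is $(I+A^2)^{-1}$. By \cite[Lemma 2.1]{Y2}, and the theorem of Davis \cite{Da} to pass from eigenvalues to matrices,
\begin{equation}\label{convex}
\{A:\ F(A)\ge c\}\ \text{ is convex for every }c\ge\Theta_n.
\end{equation}

\begin{lemma}\label{alg}
Suppose that $F(A)\ge\Theta_n$, and put $g=I+A^2$.
\begin{itemize}
\item[(a)] $A[e]+A[\xi]\ge0$ for every orthonormal pair $e,\xi$. In particular, $|A|=\lambda_1(A)$ and $\tr A\ge0$.
\item[(b)] $F(A^e)\ge F(A)-\arctan A[e]$ for every unit vector $e$.
\item[(c)] If $F(B)\ge F(A)+\ep$ with $\ep\ge0$, then $g^{-1}\cdot(B-A)\ge\frac\ep n\tr g^{-1}$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $\arctan\lambda_{n-1}+\arctan\lambda_n\ge0$, so $\lambda_{n-1}+\lambda_n\ge0$. This is (a).

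Let $R=I-2e\otimes e$. Then $A^e+A[e]\,e\otimes e=\frac12(A+RAR)$ and $F(RAR)=F(A)$. Hence (b) follows from \eqref{convex} and \eqref{elem}.

In (c), the segment from $A$ to $B-\frac\ep nI$ lies in $\{F\ge F(A)\}$ by \eqref{elem} and \eqref{convex}. Differentiate $F$ along this segment at $A$.
\end{proof}

Let $\sigma_k$ be the $k$-th elementary symmetric function of the eigenvalues, and $\sigma_k^{ij}=\partial\sigma_k/\partial A_{ij}$. By \cite[Lemma 2.1]{WdY}, applied in dimensions $n$ and $n-1$, the condition $F(A)\ge\Theta_n$ implies
\begin{equation}\label{sigma}
\sigma_k(A)\ge0\quad\text{and}\quad(\sigma_k^{ij}(A))\ge0\qquad\text{for }1\le k\le n-1.
\end{equation}
We also recall that the rows of $(\sigma_k^{ij}(D^2u))$ are divergence free for $1\le k\le n$.

\section{Gradient estimates}

\begin{proof}[Proof of Theorem \ref{grad}]
By exhausting the ball, we may assume $u\in C^2(\overline B_1)$. Let $O=\osc u$. Fix $K>(n+1)/(\pi-\osc\theta)$ and put $b=8O+K$. Consider
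$$Z(x,z)=u(x)-u(z)-b\Big(r-\frac{r^2}2\Big)-4O|z|^2,\qquad r=|x-z|\le\tfrac12,\quad|z|\le\tfrac12.$$
Suppose that $Z$ has a positive maximum at $(x,z)$. Then $0<r<\frac12$ and $|z|<\frac12$. Write $x-z=re$.

Moving $x$ along $e$ gives $D^2u(x)[e]\le-b$. Hence
$$\theta(x)\le(n-1)\frac\pi2-\arctan K,$$
and Lemma \ref{alg}(a) gives $D^2u(x)[P\xi]\ge b|P\xi|^2$ for all $\xi\in\R^n$.

Next we move along $(x+tP\xi,\,z+t\xi)$, where the distance between the two points is $r-t\,\xi\cdot e$. The second derivative test yields
$$D^2u(z)[\xi]\ge D^2u(x)[P\xi]+b(\xi\cdot e)^2-8O|\xi|^2\ge K|\xi|^2.$$
So $\theta(z)\ge n\arctan K$, and
$$\theta(z)-\theta(x)\ge(n+1)\arctan K-(n-1)\frac\pi2\ge\pi-\frac{n+1}K>\osc\theta.$$
This is impossible. Therefore $Z\le0$, and taking $z=0$ gives $|Du(0)|\le b$.
\end{proof}

\section{Hessian estimates via a three-point maximum principle}

For a unit vector $e$ and $a,b>0$, let
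$$S(x,e,a,b)=\frac{u(x+ae)-u(x)}a-\frac{u(x)-u(x-be)}b.$$
By the mean value theorem, $S$ is the difference of the values of $Du\cdot e$ at two points of the chord $[x-be,x+ae]$.

\begin{proposition}\label{three}
Let $u\in C^2(B_1)$ solve \eqref{LE}, where $\theta\ge\Theta_n$ has modulus $\omega$ and $\omega_*(1)<\infty$. Let $m>0$ and $0<\rho\le\frac14$, and assume that
\begin{equation}\label{Sm}
S(x,e,a,b)\le m\qquad\text{whenever }|x|\le\tfrac12\text{ and }a+b\le\rho.
\end{equation}
Put $\beta(t)=16(\omega_*(t)+10nmt)$. If $\ep>0$ satisfies
$$\ep+\beta(\rho)\le1\qquad\text{and}\qquad\int_0^\rho\frac{dt}{\ep+\beta(t)}\ge2m,$$
then $|D^2u(0)|\le1/\ep$.
\end{proposition}

\begin{proof}
Let $p(r)=\int_0^r(\ep+\beta)^{-1}dt$. This function is concave and belongs to $C^2((0,\rho])$. For $|x|\le\frac12$, $|e|=1$ and $r:=a+b\le\rho$, define
\begin{align*}
Z&=\frac{ab}r\Big(S(x,e,a,b)-\frac{p(r)}2-4m|x|^2\Big)\\
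&=\frac br\,u(x+ae)+\frac ar\,u(x-be)-u(x)-\frac{ab}r\Big(\frac{p(r)}2+4m|x|^2\Big).
\end{align*}
It extends continuously by $0$ to $ab=0$. We claim that $Z\le0$. Taking $x=0$ and $a=b\to0$ then gives $D^2u(0)[e]\le p'(0)=1/\ep$ for all $e$, and the proposition follows from Lemma \ref{alg}(a).

Suppose that $Z$ has a maximum $Z_0>0$ at $(x,e,a,b)$. Then $a,b>0$. By \eqref{Sm} and $p(\rho)\ge2m$, we also have $|x|<\frac12$ and $r<\rho$. Put
$$x_+=x+ae,\qquad x_-=x-be,\qquad A_\pm=D^2u(x_\pm),\qquad\bar A=\frac brA_++\frac arA_-.$$

\emph{Moving an endpoint.} As a function of $a$ alone, $(a+b)(Z-Z_0)$ has a maximum. Apart from terms affine in $a$, it equals $b\,u(x+ae)-\frac12ab\,p(a+b)$. Hence
$$A_+[e]\le p'(r)+\frac a2p''(r)\le p'(r).$$
In the same way $A_-[e]\le p'(r)$, so $\bar A[e]\le p'(r)$. By \eqref{convex}, $F(\bar A)\ge\min\theta(x_\pm)$, and this minimum is at least $\Theta_n$ and at least $\theta(x)-\omega(r)$. Lemma \ref{alg}(b) now gives
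\begin{equation}\label{lower}
F(\bar A^e)\ge\theta(x)-\omega(r)-\arctan p'(r).
\end{equation}

\emph{Rotating the chord.} The first variation in $e$ gives
\begin{equation}\label{rot}
P\big(Du(x_+)-Du(x_-)\big)=0.
\end{equation}

\emph{Sliding the middle point.} Given $\xi\in\R^n$, put $s=\xi\cdot e$ and follow the path $(x+t\xi,\,e,\,a-ts,\,b+ts)$. Along it $r$ is constant, and the endpoints are $x_\pm+tP\xi$. The second derivative at $t=0$ of the terms of $Z$ containing $u$ is
$$\bar A[P\xi]+\frac{2s}r\big(Du(x_+)-Du(x_-)\big)\cdot P\xi-D^2u(x)[\xi].$$
The middle term vanishes by \eqref{rot}. The second derivative of $\frac{ab}r(\frac p2+4m|x|^2)$ is
$$-\frac{s^2}r\big(p+8m|x|^2\big)+16m\,s\,\frac{a-b}r\,x\cdot\xi+8m\frac{ab}r|\xi|^2\le-\frac pr\,s^2+10mr|\xi|^2.$$
Here we used $ab/r\le r/4$ and $16|s||x||\xi|\le8s^2|x|^2/r+8r|\xi|^2$. The second derivative test therefore gives
$$D^2u(x)\ge\bar A^e+\frac{p(r)}r\,e\otimes e-10mrI.$$
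Applying $F$, and using \eqref{elem} and \eqref{lower}, we find
\begin{equation}\label{ode}
\arctan\frac{p(r)}r-\arctan p'(r)\le\omega(r)+10nmr=:\hat\omega(r).
\end{equation}

Put $\alpha_1=\ep+\beta(r)$ and $\alpha_0=\ep+\beta(r/2)$, so that $\alpha_0\le\alpha_1\le1$. We have $p(r)\ge\frac r2(\alpha_0^{-1}+\alpha_1^{-1})$, and hence $r/p(r)\le\frac12(\alpha_0+\alpha_1)$. Since $\hat\omega(t)/t$ is nonincreasing, the left side of \eqref{ode} equals
$$\arctan\alpha_1-\arctan\frac r{p(r)}\ge\frac{\alpha_1-\alpha_0}4=4\int_{r/2}^r\frac{\hat\omega(t)}t\,dt\ge2\hat\omega(r).$$
As $\hat\omega(r)>0$, this contradicts \eqref{ode}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\lambda=|D^2u(0)|$. If $\lambda\le4$, then \eqref{mainest} is trivial. Otherwise take $m=M$ and $\ep=2/\lambda$, and choose $\rho<\frac14$ with $\beta(\rho)=\frac12$. Then \eqref{Sm} holds and $\ep+\beta(\rho)\le1$, while $\lambda>1/\ep$. Proposition \ref{three} forces $\int_0^\rho(\ep+\beta)^{-1}dt<2M$. Hence
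$$\int_0^1\frac{dt}{\ep+\beta(t)}\le2M+2\le4M.$$
Since $\ep+\beta(t)\le160n(\lambda^{-1}+Mt+\omega_*(t))$, this proves \eqref{mainest}.

Let $\omega$ be regular and Osgood. By concavity $\omega(t)\ge\omega(1)t$ on $[0,1]$, so $Mt+\omega_*(t)\le C(\omega,M)\omega(t)$ there. The left side of \eqref{mainest} then tends to $\infty$ with $\lambda$, at a rate depending only on $\omega$ and $M$. This bounds $\lambda$. Applying the bound to $4u(x_0+\cdot/2)$ for $x_0\in B_{1/2}$ gives (b). The Appendix shows that (b) fails when $\omega$ is not Osgood.
\end{proof}

For $\omega(t)=\Lambda t$, inequality \eqref{mainest} reads
$$\log\big(1+(M+\Lambda)|D^2u(0)|\big)\le640\,nM(M+\Lambda).$$
This proves Theorem \ref{lip}(i). For the other two parts we use the following form of the proposition.

\begin{corollary}\label{small}
Let $u\in C^2(B_1)$ solve \eqref{LE} with $\theta\ge\Theta_n$ and $\Lip\theta\le\Lambda$. If \eqref{Sm} holds with $m\ge1$ and $\rho\le\frac14$, then
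$$|D^2u(0)|\le\rho^{-1}\exp\big(32m(\Lambda+10nm)\big).$$
\end{corollary}

\begin{proof}
Here $\beta(t)=kt$ with $k=16(\Lambda+10nm)$. Apply Proposition \ref{three} with $\rho/k$ in place of $\rho$, and with $\ep=\rho e^{-2mk}$.
\end{proof}

\section{Dependence on the gradient}

We now prove parts (ii) and (iii) of Theorem \ref{lip}. In both cases we find a scale $\rho$ at which \eqref{Sm} holds with $m$ independent of $M$. Replacing $u$ by $25u(\cdot/5)$ and $M$ by $5M$, we assume that the hypotheses hold on $B_5$.

\subsection{Lipschitz supercritical phases}
In this subsection, $c$ and $C$ are positive constants depending only on $n$ and $\delta$. We may assume $\delta\le1$.

\begin{proof}[Proof of Theorem \ref{lip}(ii)]
We use the Lewy-Yuan rotation \cite{Y1,Y2}, written as a Legendre transform. Put $\alpha=\delta/(2n)$ and $K=\cot\alpha$. The bound on the phase gives $D^2u>-(\cot\delta)I\ge(1-K)I$.

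Fix a point of $B_1$, translate it to the origin, and subtract a linear function so that $Du(0)=0$. Then $U=u+K|x|^2/2$ satisfies $D^2U\ge I$ on $\overline B_3$. The open set $\mathcal O=DU(B_3)$ contains $B_3$ and has diameter at most $R:=M+6K$. Let $w$ be the Legendre transform of $U$ on $\overline{\mathcal O}$. Then $Dw=(DU)^{-1}$, $|Dw(y)|\le|y|$ and $0<D^2w\le I$.

For a symmetric matrix $N$, put
$$\bar N=KI-(1+K^2)N,\qquad G(N)=F(\bar N).$$
Since $K-\frac{1+K^2}{\lambda+K}=\tan(\arctan\lambda-\alpha)$, the equation becomes
\begin{equation}\label{weq}
G(D^2w)=\theta(Dw)-n\alpha\ge\Theta_n.
\end{equation}
Moreover, for $y,z\in\overline{\mathcal O}$ and $x_y=Dw(y)$, $x_z=Dw(z)$,
\begin{equation}\label{Qw}
\begin{aligned}
Q_w(y,z)&:=w(z)-w(y)-Dw(y)\cdot(z-y)\\
&=U(x_y)-U(x_z)-z\cdot(x_y-x_z)\ge\tfrac12|x_y-x_z|^2.
\end{aligned}
\end{equation}

Let $\eta(y)=(1-|y|^2)^j$ and $\ep=e^{-\mu R}$, where $j\ge2$ and $\mu\ge1$ will be chosen below. We claim that
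\begin{equation}\label{claimw}
Q_w(y,z)\ge\ep\big(\eta(y)e^{\mu|z-y|}-e^\mu\big)\qquad\text{for }y\in\overline B_1,\ z\in\overline{\mathcal O}.
\end{equation}
If not, the difference of the two sides has a negative minimum at some $(y,z)$. Since $Q_w\ge0$, we have $\eta(y)>0$ and $r:=|z-y|>1$. On $\overline B_1\times\partial\mathcal O$ we have $Q_w\ge2$ by \eqref{Qw}, so $z\in\mathcal O$. Write
$$z-y=re,\qquad H=\ep\eta(y)\exp(\mu r),\qquad\gamma=D\log\eta(y),\qquad N_y=D^2w(y),\qquad N_z=D^2w(z).$$
Varying $z$ and $y$ separately gives
\begin{equation}\label{firstw}
Dw(z)-Dw(y)=\mu He,\qquad N_z[e]\ge\mu^2H,\qquad rN_ye=H(\mu e-\gamma).
\end{equation}
Along the path $(y+t\xi,\,z+tP\xi)$, with $s=\xi\cdot e$, the second derivative test gives
\begin{equation}\label{secondw}
(N_z^e-N_y)[\xi]-r\,D^3w(y)(\xi,\xi,e)+2sN_y(\xi,e)\ge H\Big((\gamma\cdot\xi-\mu s)^2+D^2\log\eta\,[\xi]\Big).
\end{equation}

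We trace \eqref{secondw} against $\mathcal L=(1+K^2)(I+\bar N_y^2)^{-1}$, which satisfies $cI\le\mathcal L\le CI$. By Lemma \ref{alg}(b) for $\bar N_z$, and then by \eqref{weq} and \eqref{firstw},
$$G(N_z^e)\ge G(N_z)+\arctan K-\arctan\bar N_z[e]\ge G(N_y)-\Lambda\mu H+c\mu^2H.$$
So if $\mu\ge C\Lambda$, Lemma \ref{alg}(c) gives $\mathcal L\cdot(N_z^e-N_y)\le-c\mu^2H$. Differentiating \eqref{weq} in the direction $e$ gives $|\mathcal L\cdot D^2w_e|\le\Lambda|N_ye|$ at $y$. Using \eqref{firstw} and $r>1$, we arrive at
$$c\mu^2+c|\mu e-\gamma|^2\le C(1+\Lambda)|\mu e-\gamma|+C|D^2\log\eta|.$$
A direct computation shows $|D^2\log\eta|\le2j+\frac3{2j}|\gamma|^2$. Hence
$$\mu^2+|\gamma|^2\le C(1+\Lambda)^2+Cj+\frac Cj|\gamma|^2.$$
This is impossible if we first take $j=j(n,\delta)$ large, and then take $\mu$ to be a large multiple of $1+\Lambda$. So \eqref{claimw} holds.

Now take $y=0$ and $z=DU(x)$. If $|z|\ge2$, then \eqref{claimw} and \eqref{Qw} give $\ep\le Q_w(0,z)\le z\cdot x\le R|x|$. Thus $|x|\le\rho:=\ep/(2R)$ implies $|DU(x)|<2$, and so $|Du(x)-Du(0)|\le2+K$. The center was an arbitrary point of $B_1$, so \eqref{Sm} holds with $m=2+K$. Since $\log(1/\rho)\le CM(1+\Lambda)$, Corollary \ref{small} completes the proof.
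\end{proof}

\subsection{Constant phases}
In this subsection $\theta\ge\Theta_n$ is constant, and $C$ depends only on $n$. We may assume that $Du(0)=0$, so that $|Du|\le M$, and that $M$ is larger than a dimensional constant. Put
$$L=100n(n+6),\qquad\mu=L\log M,\qquad\kappa=\frac\mu{16n},\qquad\rho=M^{-L},\qquad\rho_1=\rho e^{-\mu M}.$$
For large $M$,
\begin{equation}\label{param}
\kappa\ge2,\qquad16n\mu\rho\le1,\qquad M\mu^3\rho^2\le1.
\end{equation}
Let $\psi(r)=1+\mu^{-1}\log(1+r/\rho_1)$ and $Q(x,z)=u(z)-u(x)-Du(x)\cdot(z-x)$. On $B_4$ define
$$\Phi(x)=\max\Big\{0,\ \sup_{0<|h|\le\rho}\Big(\frac{Q(x,x+h)}{|h|}-\psi(|h|)\Big)\Big\}.$$
Since $Q(x,x+h)\le M|h|$ and $\psi(\rho)>M$, we have $0\le\Phi\le M$, and a positive supremum is not attained at $|h|=\rho$. Since $u$ is smooth and $\psi\ge1$, only those $h$ outside a fixed neighborhood of $0$ contribute. Hence $\Phi$ is semiconvex, and so it is twice differentiable almost everywhere.

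Let $g=I+(D^2u)^2$ and $g^{-1}=(g^{ij})$. Differentiating \eqref{LE} gives $g^{ij}u_{ijk}=0$.

\begin{lemma}\label{sub}
At almost every point of $\{\Phi>0\}$,
$$g^{ij}\Phi_{ij}\ge\kappa\big(\tr g^{-1}+|g^{-1}D\Phi|\big)-\kappa^2\rho^2.$$
\end{lemma}

\begin{proof}
Let $\Phi(x)>0$, and let $\Phi$ be twice differentiable at $x$. Let $h=re$ attain the supremum, with $0<r<\rho$ and $|e|=1$. Put $z=x+h$, $A=D^2u(x)$ and $A_z=D^2u(z)$. The function
$$(x',z')\mapsto Q(x',z')-|z'-x'|\big(\psi(|z'-x'|)+\Phi(x')\big)$$
has a local maximum at $(x,z)$. Let $f(t)=t(\psi(t)+\Phi(x))$. Write $f',f''$ for its derivatives at $r$, and put $q=f'/r$. Varying $z'$ and $x'$ separately gives
\begin{equation}\label{firstP}
Du(z)-Du(x)=f'e,\qquad A_z\le f''e\otimes e+qP,\qquad D\Phi(x)=qe-Ae.
\end{equation}
From the first identity and the definition of $\psi$,
\begin{equation}\label{qf}
\frac1r\le q\le\frac Mr,\qquad0\le f''\le\frac2{\mu r}\le\frac q2.
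\end{equation}
For $\xi\in\R^n$ and $d\in\R$, follow the path $(x+t\xi,\,z+t\xi+td\,e)$ and put $s=\xi\cdot e$. The second derivative test, with the last identity in \eqref{firstP}, gives
$$r\,D^2\Phi[\xi]+r\,D^3u(x)(\xi,\xi,e)\ge A_z[\xi+de]-A[\xi]-2qds-f''d^2.$$

Choose $\ell\perp e$ with $|\ell|\le\kappa r$ and $\ell\cdot g^{-1}e=\kappa r|Pg^{-1}e|$. Take $d=-s-\ell\cdot\xi$, and define
$$X\xi=P\xi-(\ell\cdot\xi)e,\qquad B=X^TA_zX+q\,e\otimes e.$$
The last inequality becomes
\begin{equation}\label{secondP}
r\,D^2\Phi[\xi]+r\,D^3u(x)(\xi,\xi,e)\ge(B-A)[\xi]+(q-f'')\big(s^2+2s\,\ell\cdot\xi\big)-f''(\ell\cdot\xi)^2.
\end{equation}

We next bound $F(B)$ from below. Let $e'=(e+\ell)/|e+\ell|$. By \eqref{firstP}, \eqref{qf} and \eqref{param},
$$A_z[e']\le f''+q|\ell|^2\le\frac3{\mu r}.$$
We have $Xe=0$, and $X$ maps $e^\perp$ onto $e'^\perp$ with singular values in $[1,\sqrt{1+|\ell|^2}]$. By the min-max principle, the eigenvalues of $X^TA_zX$ on $e^\perp$ are those of the form $A_z$ on $e'^\perp$, multiplied by factors in $[1,1+|\ell|^2]$. Such a factor changes an arctangent by at most $|\ell|^2$. Lemma \ref{alg}(b) and \eqref{param} therefore give
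$$F(B)\ge\theta-\arctan\frac3{\mu r}-n|\ell|^2+\arctan\frac1r\ge\theta+\frac{\mu r}4-n\mu^2r^2-r\ge\theta+\frac{\mu r}8.$$
By Lemma \ref{alg}(c), $g^{-1}\cdot(B-A)\ge2\kappa r\tr g^{-1}$.

Now trace \eqref{secondP} against $g^{-1}$ and divide by $r$. By \eqref{qf} we have $f''|\ell|^2/r\le\kappa$, and by \eqref{param} we have $\kappa\le1/(4r)$. Hence
\begin{align*}
g^{ij}\Phi_{ij}&\ge\kappa\tr g^{-1}+\frac q{2r}\,g^{-1}[e]+\kappa q|Pg^{-1}e|\\
&\ge\kappa\tr g^{-1}+\kappa q|g^{-1}e|+\frac{g^{-1}[e]}{4r^2}.
\end{align*}
Finally, $|g^{-1}Ae|^2\le g^{-1}[e]$. So \eqref{firstP} gives
$$\kappa|g^{-1}D\Phi|\le\kappa q|g^{-1}e|+\kappa\sqrt{g^{-1}[e]}\le\kappa q|g^{-1}e|+\frac{g^{-1}[e]}{4r^2}+\kappa^2r^2,$$
which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lip}(iii)]
Let $v=\sqrt{\det g}$ and $T=vg^{-1}$. The matrix $T$ is the derivative of $A\mapsto\operatorname{Im}\big(e^{-i\theta}\det(I+iA)\big)$ at $A=D^2u$. So it is a linear combination of the matrices $(\sigma_k^{ij})$ with bounded constant coefficients. In particular, it is divergence free, and $\tr T\le C\sum_{k=0}^{n-1}\sigma_k$ by \eqref{sigma}. We also have
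\begin{equation}\label{y2}
\dv\big(TD|Du|^2\big)=2nv-2\tr T.
\end{equation}

We first bound the volume, as in \cite{WdY}. For a cutoff function $\eta$ and $1\le k\le n-1$, \eqref{sigma} gives
$$k\int\eta\sigma_k=-\int\sigma_k^{ij}u_i\eta_j\le CM\int|D\eta|\,\sigma_{k-1}.$$
By induction, $\int_{B_{9/2}}\tr T\le CM^{n-1}$. Testing \eqref{y2} with a cutoff function and integrating by parts twice, we get
$$V:=\int_{B_4}v\le CM^{n+1}.$$

Since $\Phi$ is semiconvex, its distributional Hessian is a measure with nonnegative singular part. Also, $D\Phi=0$ and $D^2\Phi\ge0$ almost everywhere on $\{\Phi=0\}$. Lemma \ref{sub} therefore gives the inequality of measures
$$\nu:=\dv(TD\Phi)+\kappa^2\rho^2v\ \ge\ \kappa\,\mathcal E,\qquad\text{where }\ \mathcal E:=\mathbf 1_{\{\Phi>0\}}\tr T+|TD\Phi|.$$
Put $E(s)=\int_{B_s}\mathcal E$. For every Lipschitz function $\eta$ with $0\le\eta\le1$ and compact support in $B_4$,
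\begin{equation}\label{test}
\kappa\int\eta\,\mathcal E\le\int\eta\,d\nu\le-\int TD\Phi\cdot D\eta+\kappa^2\rho^2V.
\end{equation}
Taking $\eta$ smooth and integrating by parts once more, we obtain $E(3)\le CMV$. Taking $\eta=1$ on $B_s$, $\eta=0$ outside $B_{s+2/\kappa}$ and $|D\eta|\le\kappa/2$, we obtain
$$E(s)\le\tfrac12E(s+2/\kappa)+\kappa\rho^2V\qquad\text{for }s+2/\kappa\le3.$$
Iteration gives $E(2)\le2^{1-\kappa/2}E(3)+2\kappa\rho^2V$. Our choice of $L$ ensures $2^{-\kappa/2}\le M^{-n-6}$. Hence
\begin{equation}\label{tiny}
E(2)+\kappa^2\rho^2V\le CM^{-4}.
\end{equation}

Now let $\eta$ be a smooth cutoff function supported in $B_2$ and equal to $1$ on $B_{3/2}$. We test \eqref{y2} with $\eta\Phi$ and use
$$\dv\big(TD(\eta\Phi)\big)\le\eta\,\nu+2|TD\Phi||D\eta|+\Phi\,|T\cdot D^2\eta|.$$
By \eqref{test} and \eqref{tiny},
$$2n\int\eta\Phi v=2\int\eta\Phi\tr T+\int|Du|^2\dv\big(TD(\eta\Phi)\big)\le CM^3\big(E(2)+\kappa^2\rho^2V\big)\le\frac CM.$$

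The graph of $Du$ is a minimal submanifold with Laplacian $v^{-1}\dv(TD\,\cdot)$. Fix $x_0\in B_1$. Since $\nu\ge0$, the nonnegative Lipschitz function
$$\Phi+\frac{\kappa^2\rho^2}{2n}\big(|x-x_0|^2+|Du-Du(x_0)|^2\big)$$
is weakly subharmonic on the graph. We apply the mean value inequality on minimal submanifolds \cite{MiS}, in the ball of $\R^{2n}$ of radius $\frac12$ about $(x_0,Du(x_0))$. For large $M$ it gives
$$\Phi(x_0)\le C\int_{B_{3/2}}\Phi v+C\kappa^2\rho^2V\le\frac CM\le1.$$

Thus $Q(x,x+h)\le(1+\psi(\rho_1))|h|\le3|h|$ for $x\in B_1$ and $|h|\le\rho_1$. Since
$$S(x,e,a,b)=\frac{Q(x,x+ae)}a+\frac{Q(x,x-be)}b,$$
condition \eqref{Sm} holds at the scale $\rho_1$ with $m=6$. Corollary \ref{small} now gives $|D^2u(0)|\le C/\rho_1\le\exp(CM\log M)$.
\end{proof}

\section{Application to the Dirichlet problem}

Let $\Omega\subset\R^n$ be a bounded, uniformly convex domain. By \cite[Corollary 1.1]{BMS}, for every $C^2$ phase $\theta:\overline\Omega\to[\Theta_n,n\pi/2)$ and every $\varphi\in C(\partial\Omega)$, equation \eqref{LE} has a solution in $C^3(\Omega)\cap C(\overline\Omega)$ with boundary values $\varphi$. We extend this to Osgood phases by approximation, in the manner of \cite{Z,CZZ}.

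\begin{theorem}\label{Diri}
Let $\theta:\overline\Omega\to[\Theta_n,n\pi/2)$ have a regular Osgood modulus $\omega$, and let $\varphi\in C(\partial\Omega)$. Then \eqref{LE} has a unique viscosity solution $u\in C(\overline\Omega)$ with $u=\varphi$ on $\partial\Omega$. It belongs to $C^{1,1}_{\rm loc}(\Omega)$, and it is a uniform limit of solutions which are smooth in $\Omega$ and whose phases have modulus $\omega$.
\end{theorem}

\begin{proof}
Extend $\theta$ to $\R^n$ by composing it with the nearest point projection onto $\overline\Omega$, and mollify. This gives smooth phases $\theta_k\to\theta$ with modulus $\omega$ and values in $[\min\theta,\max\theta]$. Let $u_k$ be the corresponding solutions with boundary values $\varphi$. They are smooth in $\Omega$ by Schauder theory.

Let $h$ be the harmonic extension of $\varphi$. Let $\underline u$ be the solution with boundary values $\varphi$ and a constant phase in $(\max\theta,n\pi/2)$. By Lemma \ref{alg}(a) and the maximum principle, $\underline u\le u_k\le h$. We apply Theorems \ref{grad} and \ref{main}, after scaling, on small balls where $\osc\theta_k\le\pi/2$. They bound $Du_k$ and $D^2u_k$ on compact subsets of $\Omega$, uniformly in $k$. Hence a subsequence converges uniformly on $\overline\Omega$ to a viscosity solution $u\in C^{1,1}_{\rm loc}(\Omega)$.

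Let $\tilde u$ be another viscosity solution with the same boundary values, and suppose that $\max(\tilde u-u)>0$. Fix a small $t>0$. For large $k$, the function $\tilde u-u_k+t|x|^2$ attains its maximum at a point $x_k$ in a fixed compact subset of $\Omega$. Since $D^2u_k(x_k)$ is bounded,
$$\theta(x_k)\le F\big(D^2u_k(x_k)-2tI\big)\le\theta_k(x_k)-c$$
with $c>0$ independent of $k$. This contradicts $\theta_k\to\theta$. The case $\max(u-\tilde u)>0$ is symmetric.
\end{proof}

\begin{proof}[Proof of Corollary \ref{visc}]
Apply Theorem \ref{Diri} on $B_s$, where $\frac34\le s<1$, with $\varphi=u$. By uniqueness, $u$ is the uniform limit of the $u_k$. The interior bounds for $D^2u_k$ from Theorems \ref{grad} and \ref{main} pass to the limit.
\end{proof}

\section{Appendix}

Let $\omega$ be any nonzero modulus and let $0<\ep<1$. Let $\omega_\ep$ be a mollification of $t\mapsto\omega(|t|)$ which differs from it by at most $\ep$. Since $\omega$ is subadditive, $\omega_\ep$ has modulus $\omega$. Define
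$$u_\ep(x)=f_\ep(x_1)+\frac n2\sum_{i=2}^nx_i^2,\qquad f_\ep''=\frac1{2\ep+\omega_\ep},\qquad f_\ep(0)=f_\ep'(0)=0.$$
This function is smooth and convex. Its phase is
$$\theta_\ep=\frac\pi2-\arctan\big(2\ep+\omega_\ep(x_1)\big)+(n-1)\arctan n.$$
It has modulus $\omega$, and its values lie in $[\Theta_n+\frac12,\ \frac{n\pi}2-(n-1)\arctan\frac1n]$. Moreover,
\begin{equation}\label{example}
|D^2u_\ep(0)|\ge\frac1{3\ep},\qquad\osc_{B_1}Du_\ep\le2n+2\int_0^1\frac{dt}{\ep+\omega(t)}.
\end{equation}

If $\omega$ is not Osgood, then the gradients stay bounded as $\ep\to0$ and the Hessians do not. So (b) in Theorem \ref{main} fails, even for convex solutions whose phases lie in a compact subinterval of $(\Theta_n,n\pi/2)$. The limit of the $u_\ep$ is a viscosity solution which is not $C^{1,1}$, so Corollary \ref{visc} fails as well.

For $\omega(t)=\Lambda t$, let $M$ be the right side of the second inequality in \eqref{example}. Then
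$$|D^2u_\ep(0)|\ge\frac{e^{\Lambda(M-2n)/2}-1}{3\Lambda}.$$
Hence the term $\Lambda M$ in parts (i) and (ii) of Theorem \ref{lip} is necessary. For constant phases in $[\pi/2,n\pi/2)$, which include $\Theta_n$ when $n\ge3$, the examples of \cite[Theorem 1.3]{MS} show that an exponent of order $M$ is necessary.

Finally, consider the radial functions in \cite[Appendix II]{D2}, proposed there to show that the Lipschitz condition cannot be weakened. In the notation of that paper they satisfy $|Du_\ep(x)|=1/f(|x|+\ep)$, where $1/f(t)\to\infty$ as $t\to0$. Their gradients are thus not uniformly bounded, so they are consistent with Theorem \ref{main}.

\end{document}
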